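\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Gr}{\mathrm{Gr}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\gm}{{\mathbf G}_m}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{questionintro}[thmintro]{Question}
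\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Algebraic vs.\ motivic vector bundles on punctured affine spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which vector bundles on the affine quadric $Q_{2n-1}$ descend along the $\A^1$-weak equivalence $Q_{2n-1}\to\A^n\setminus 0$. We show that descent fails in every characteristic $p>0$, for infinitely many $n$, and that it already fails in rank $n-p-1$. The obstruction is a divisibility property of a local Chern class which algebraic bundles satisfy and motivic bundles need not. It also gives congruences for Chern classes on projective spaces, and shows that no topologically non-trivial rank $2$ bundle on $Q_{11}$ descends over a ring of algebraic integers.
\end{abstract}

\section{Introduction}
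Let $X$ be a smooth variety over a field. Denote by $\mathcal V_r(X)$ the set of rank $r$ algebraic vector bundles on $X$ up to isomorphism, and by $\Gr_r$ the infinite Grassmannian. Passing to classifying maps in the $\A^1$-homotopy category defines a function
\[
\mathfrak M_{r,X}\colon \mathcal V_r(X)\longrightarrow [X,\Gr_r]_{\A^1}.
\]
Elements of the target are called motivic vector bundles. The function is bijective if $X$ is affine \cite[Theorem 1]{AHW}. In general one chooses a Jouanolou device, that is, a vector bundle torsor $\pi\colon\tilde X\to X$ with $\tilde X$ affine. Then $\mathfrak M_{r,X}$ is surjective exactly when every rank $r$ bundle on $\tilde X$ descends along $\pi$.

The basic example is $U_n=\A^n\setminus 0$. Its Jouanolou device is the quadric $Q_{2n-1}=\{\sum_i x_iy_i=1\}$, with $\pi(x,y)=x$. Our main result is the following.

\begin{thmintro}[See Theorem \ref{thm:nondescent}]\label{intro:main}
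Let $k$ be an algebraically closed field of characteristic $p>0$, and let $d\geq p$. There is an integer $m\geq 1$ such that, for every sufficiently large multiple $n$ of $m$, the quadric $Q_{2n-1}$ carries a stably trivial bundle of rank $n-d-1$ that is not pulled back from $U_n$. In particular, $\mathfrak M_{n-p-1,U_n}$ fails to be surjective for infinitely many $n$.
\end{thmintro}

\begin{remintro}
Asok and Fasel \cite{AF} proved that the fifteen rank $2$ topological bundles on the complex quadric $Q_{11}$ are algebraizable. They pointed out that this turns the algebraizability problem for rank $2$ bundles on $\PP^5$ into a descent problem. With Hopkins, they later lifted the Rees bundles to motivic bundles \cite{AFH}. Asok, Bachmann and Hopkins have since announced that all topological bundles on the Jouanolou device of $\PP^n_{\cplx}$ are algebraic \cite{ABH}. Descent is therefore what remains of the classical problem. The introduction of \cite{AFH} records that its authors knew no smooth variety, over any field, for which $\mathfrak M_{r,X}$ is not surjective.
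\end{remintro}

To a bundle $E$ of rank $r\leq n-1$ on $U_n$ we attach a local Chern class $c(E)\in\Z/(n-1)!$. It depends only on $\pi^*E$. Over $\cplx$ it plays the role of the class of $E\oplus\O^{n-1-r}$ in $\pi_{2n-1}(BU(n-1))\cong\Z/(n-1)!$. Complex Stiefel fibrations have sections when $n$ is highly divisible \cite{James,AW}, so in topology this class can be a generator however large $n-r$ is. Algebraic bundles behave differently.

\begin{thmintro}[See Theorem \ref{thm:divisibility}]\label{intro:div}
Let $A$ be a field or a discrete valuation ring, and let $E$ be a vector bundle of rank $r$ on $\A^n_A\setminus 0$, where $1\leq r\leq n-1$. Let $c\in\Z$ represent $c(E)$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The image of $c$ in $A$ is divisible by $(n-r-1)!$.
\item If $n>2r$ and $r!\neq0$ in $A$, the image of $c$ in $A$ is divisible by $(n-1)!/r!$.
\end{enumerate}
In particular, over a field of characteristic $p$, if $n>p$ and $n-r>\min(p,r)$, then $p$ divides $c$.
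\end{thmintro}

For $p=2$ the bound on $n-r$ is sharp (Example \ref{ex:Ee}). The theorem has the following consequences for projective spaces and for the bundles of \cite{AF}.

\begin{corintro}[See Corollaries \ref{cor:projective} and \ref{cor:Q11}]
\leavevmode
\begin{enumerate}[noitemsep,topsep=1pt]
\item Let $F$ be a bundle of rank $r\geq1$ on $\PP^{n-1}$ in characteristic $p$, with Chern polynomial $\prod_{i=1}^r(1+\lambda_ih)$, $\lambda_i\in\cplx$. If $n>p$ and $n-r>\min(p,r)$, then the integer $(n-1)!\sum_i\binom{\lambda_i}{n}$ is divisible by $p$.
\item Every rank $2$ bundle on $\A^6\setminus0$ over the ring of integers of a number field is topologically trivial on $\cplx^6\setminus 0$.
\end{enumerate}
\end{corintro}

We do not settle the descent problem over $\cplx$. Over a field of characteristic $0$ the factorials are invertible and Theorem \ref{intro:div} is empty. For a complex bundle, the theorem only identifies primes at which it must have bad reduction. A positive answer to the following question for $n=6$ would yield a non-algebraizable bundle on $\PP^5_{\cplx}$ (Example \ref{ex:P5}).

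\begin{questionintro}
If $E$ has rank $r<n/2$ on $\A^n_{\cplx}\setminus0$, is $c(E)$ divisible by $(n-1)!/r!$ in $\Z/(n-1)!$?
\end{questionintro}

Section \ref{s:chern} defines $c(E)$ and proves its invariance. In Section \ref{s:div} we express it as a trace of Atiyah classes, with values in local cohomology. Newton's identity can be applied $n-r-1$ times to this trace, and the factorial appears because the Atiyah classes of the coordinate vector fields commute. Section \ref{s:construction} constructs bundles on quadrics whose invariant is prime to $p$ and deduces the remaining results. In characteristic $0$, sections of Stiefel varieties were obtained by Gant and Williams \cite{GW} using complex realization. We need the $p$-primary statement in characteristic $p$, so we give a direct construction.

\subsubsection*{Notation/Preliminaries}
Throughout, $A$ is a field or a discrete valuation ring, $n\geq2$, and $R=A[x_1,\ldots,x_n]$. We put $Z=V(x_1,\ldots,x_n)$ and $U=\Spec R\setminus Z$. Every finitely generated $R$-module has a finite free resolution. Tensor products of complexes are derived. A perfect complex $K$ is \emph{supported on $Z$} if it is acyclic on $U$, and we then set $\chi(K)=\sum_i(-1)^i\operatorname{rank}_AH_i(K)$. By d\'evissage, $\chi$ identifies the Grothendieck group of such complexes with $\Z$. The Koszul complex of $x_1,\ldots,x_n$ is a generator.

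We write $T=\A^1/(\A^1\setminus0)$, so that $U_n\simeq\gm\wedge T^{\wedge(n-1)}$. Over an algebraically closed field and for $n\geq3$, the degree gives a bijection $[U_n,U_n]_{\A^1}\cong\Z$ \cite[Corollary 6.43]{Morel}. The degree can be read off in motivic cohomology. For $e\geq 1$, the morphism $f_e=(x_1^e,x_2,\ldots,x_n)$ has degree $e$.

\section{A local Chern class}\label{s:chern}
In this section we define the invariant and show that it can be computed after pullback to the quadric.

\subsection{Derived exterior powers}
Let $M$ be a finitely generated module over a regular ring of finite dimension. Choose a finite projective resolution $P$, and let $\mathbf P$ be the corresponding simplicial module. We write $\Lambda^mM$ for the normalized complex of $\Lambda^m\mathbf P$ \cite{DP}. It is a perfect complex, well defined up to homotopy equivalence and compatible with flat base change. Where $M$ is locally free it is the usual exterior power. Its class in $K_0$ is $\lambda^m[M]$; see \cite[\S4]{GS}.

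Iterated comultiplication and multiplication in the exterior algebra give, through the Eilenberg--Zilber equivalence, morphisms
\[
\Delta_j\colon\Lambda^mM\longrightarrow M^{\otimes j}\otimes\Lambda^{m-j}M,\qquad
\mu_j\colon M^{\otimes j}\otimes\Lambda^{m-j}M\longrightarrow\Lambda^mM .
\]
They satisfy $\Delta_{j+1}=(1\otimes\Delta_1)\Delta_j$ and $\mu_{j+1}=\mu_j(1\otimes\mu_1)$. Moreover $\Delta_m\mu_m$ is the antisymmetrizer $a_m=\sum_{\sigma\in S_m}\operatorname{sgn}(\sigma)\sigma$ on $M^{\otimes m}$.

\begin{lem}\label{lem:partial}
Let $M$ be a finitely generated $R$-module of generic rank $\rho$. The partial trace of $\Delta_j\mu_j$ over the factor $\Lambda^{m-j}M$ is the endomorphism $\binom{\rho-j}{m-j}a_j$ of $M^{\otimes j}$.
\end{lem}

\begin{proof}
Let $(P,\mathrm d)$ be any bounded, non-negatively graded complex of finite free modules over any ring, with Euler characteristic $\rho$. Using the shuffle map, the Alexander--Whitney map and the supertrace, we represent the partial trace by a chain endomorphism $\theta(\mathrm d)$ of $P^{\otimes j}$. This construction commutes with base change and with isomorphisms of complexes.

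Adjoin a variable $t$. After inverting $t$, multiplication by $t^i$ on $P_i$ is an isomorphism between $(P,t\mathrm d)$ and $(P,\mathrm d)$. It acts by a scalar in each degree of $P^{\otimes j}$, so $\theta(t\mathrm d)=\theta(\mathrm d)$. This equality then holds before inverting $t$, and setting $t=0$ gives $\theta(\mathrm d)=\theta(0)$.

We may therefore assume $\mathrm d=0$. Then $P$ is defined over $\Z$, and it suffices to check the formula over $\Q$. Homotopic endomorphisms of $P^{\otimes j}$ are now equal, so we may compute in the derived category. There $\Lambda^{m-j}P$ is the image of the idempotent $a_{m-j}/(m-j)!$, and $\Delta_j\mu_j$ is induced by $a_m/(m-j)!$. The partial trace of $a_l$ over the last factor is $(\rho-l+1)a_{l-1}$. Applying this for $l=m,\ldots,j+1$ gives the formula.
\end{proof}

Let $E$ be a bundle of rank $r\leq n-1$ on $U$, and let $M$ be a finitely generated $R$-module extending it. The module $M'=M\oplus R^{n-1-r}$ is locally free of rank $n-1$ on $U$, so $\Lambda^nM'$ is supported on $Z$. We define
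\[
c(M)=\chi(\Lambda^nM')\in\Z .
\]
This integer is unchanged on passing to the fraction field of $A$, or to an extension of that field.

\subsection{Invariance}
The next argument uses the even-dimensional quadric, as do the known proofs that the factorial in Suslin's theorem on unimodular rows is necessary; compare \cite{MK}.

\begin{prop}\label{prop:invariance}
Suppose $A$ is a field. Let $F_0,F_1$ be bundles of rank $n-1$ on $U$, with finitely generated extensions $M_0,M_1$. If $\pi^*F_0\cong\pi^*F_1$ on $Q_{2n-1}$, then $c(M_0)\equiv c(M_1)\bmod (n-1)!$.
\end{prop}

\begin{proof}
Let $Q_{2n}=\{\sum_ix_iy_i=z(1-z)\}$. The projection $q\colon Q_{2n}\to\A^n$ to the $x$-coordinates is flat. The fiber $q^{-1}(0)$ is the disjoint union of two affine spaces $Z_0$ and $Z_1$, on which $z=0$ and $z=1$ respectively. Put $\beta=[\O_{Z_0}]$. The complement of $Z_0$ is $\A^1$-contractible \cite{ADF}, so the localization sequence shows that $K_0(Q_{2n})$ is free with basis $1,\beta$.

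The class of the origin vanishes in $K_0(\A^n)$. Hence $[\O_{Z_1}]=-\beta$, and so $\beta^2=0$. Near $Z_0$, the sheaf $\O_{Z_0}$ is resolved by the Koszul complex of $n$ functions. Thus the Adams operations satisfy $\psi^i\beta=i^n\beta$ \cite{GS}. It follows that $\lambda_t(j\beta)=1+j\beta\sum_{i\geq1}(-1)^{i-1}i^{n-1}t^i$ for $j\in\Z$, and therefore
\begin{equation}\label{eq:lambda}
\lambda^n(n-1+j\beta)=j\beta\sum_{i=1}^n(-1)^{i-1}\binom{n-1}{i-1}i^{n-1}=(-1)^{n-1}(n-1)!\,j\beta .
\end{equation}

Cover $Q_{2n}$ by $V_0=\{z\neq1\}$ and $V_1=\{z\neq0\}$. The map $(x,y,z)\mapsto(x,y/(z(1-z)))$ is a morphism $V_0\cap V_1\to Q_{2n-1}$ over $U$. By hypothesis, we can thus glue $q^*M_0|_{V_0}$ and $q^*M_1|_{V_1}$ to a coherent sheaf $\mathcal M$ of rank $n-1$. The homology of $\Lambda^n\mathcal M$ is supported on $Z_0\sqcup Z_1$, and on $V_i$ it is the pullback of the homology of $\Lambda^nM_i$. Hence $\lambda^n[\mathcal M]=(c(M_0)-c(M_1))\beta$. Now compare with \eqref{eq:lambda}.
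\end{proof}

In particular, the class $c(E)\in\Z/(n-1)!$ of $c(M)$ does not depend on the choice of $M$. Over a field it depends only on $\pi^*E\oplus\O^{n-1-r}$.

\begin{ex}\label{ex:Ee}
For $e\geq1$, let $M_e$ be the cokernel of $(x_1^e,x_2,\ldots,x_n)\colon R\to R^n$, and put $E_e=M_e|_U=f_e^*E_1$. The complex $\Lambda^nM_e$ is quasi-isomorphic to the Koszul complex of this sequence \cite[I.4.3.1]{Illusie}. So $c(E_e)=e$.

If $n$ is even, a symplectic form gives a surjection $E_1\to\O$. Its kernel is the null-correlation bundle, of rank $n-2$. The surjection splits on $Q_{2n-1}$, so the kernel has $c=1$, in every characteristic.
\end{ex}

\section{Divisibility of the local Chern class}\label{s:div}
In this section we prove Theorem \ref{intro:div}. Computing local characteristic classes from the derivatives of a differential goes back to Ang\'eniol and Lejeune-Jalabert \cite{ALJ}. We combine this with the multilinear form of the Cayley--Hamilton theorem, as in \cite{Procesi}. The point is to retain supports throughout and never to divide by an integer.

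\subsection{Atiyah classes and traces with supports}
Write $\partial_i=\partial/\partial x_i$. For an $R$-module $P$, let $J_i(P)$ be $P\oplus P$ with the action $a(v,w)=(av,aw+\partial_i(a)v)$. The functorial exact sequence $0\to P\to J_i(P)\to P\to0$ defines the Atiyah class $\mathrm{at}_i\in\Ext^1(K,K)$, which is natural in $K\in D(R)$. We normalize its sign so that on a complex of based free modules it is represented by the matrix $\partial_i\mathrm d$. This description shows that $\mathrm{at}_i$ vanishes on $R$ and obeys the Leibniz rule for tensor products. Differentiating $\mathrm d^2=0$ twice shows that $\mathrm{at}_i\mathrm{at}_j=-\mathrm{at}_j\mathrm{at}_i$.

To dispose of signs, let $\Xi$ be the exterior algebra over $R$ on generators $\xi_1,\ldots,\xi_n$ of cohomological degree $-1$, with zero differential. It is a commutative monoid in $D(R)$. Let $\cC$ be the symmetric monoidal category with the same objects as $D(R)$ and with
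\[
\Hom_{\cC}(K,L)=\Hom_{D(R)}(K,L\otimes\Xi)=\bigoplus_{I\subset\{1,\ldots,n\}}\Ext^{|I|}(K,L)\,\xi_I .
\]
Morphisms are composed using the product of $\Xi$. Perfect complexes are dualizable in $\cC$. The endomorphisms $u_i=\mathrm{at}_i\xi_i$ commute with one another and with the morphisms of $D(R)$. On a tensor product, $u_i=u_i\otimes1+1\otimes u_i$. Put $u_B=\prod_{i\in B}u_i$. Since $\Ext^j(R,R)=0$ for $j>0$, on any perfect complex we have
\begin{equation}\label{eq:traceless}
\tr(u_B)=0\qquad\text{for }B\neq\emptyset .
\end{equation}

Let $\Gamma=\bigotimes_i(R\to R[1/x_i])$ be the complex computing local cohomology along $Z$, with augmentation $\epsilon\colon\Gamma\to R$. Its only cohomology is $H^n_Z(R)$. This is a free $A$-module whose basis consists of the monomials with all exponents negative.

For perfect complexes $K,L$ we set $\Hom_Z(K,L)=\Hom_{\cC}(K,L\otimes\Gamma)$. Its elements can be composed on either side with morphisms of $\cC$. An element $f$ has an underlying morphism $\bar f=(1\otimes\epsilon)f$. Dualizability gives partial traces, and a trace
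\[
\tr_Z\colon\Hom_Z(K,K)\longrightarrow\Hom_{\cC}(R,\Gamma)=H^n_Z(R)\,\xi_1\cdots\xi_n .
\]
We will use the following three facts.
\begin{enumerate}[label=(T\arabic*),topsep=2pt,itemsep=1pt]
\item If $f\in\Hom_Z(K,L)$ and $g\in\Hom_{\cC}(L,K)$, then $\tr_Z(fg)=\tr_Z(gf)$. This holds for dualizable objects of any symmetric monoidal category.
\item If $f,g\in\Hom_Z(K,K)$, then $f\bar g=\bar fg$. Indeed, the maps $\epsilon\otimes1$ and $1\otimes\epsilon$ from $\Gamma\otimes\Gamma$ to $\Gamma$ agree after composition with $\epsilon$. They are therefore equal, because the cohomology of $\Gamma\otimes\Gamma$ is supported on $Z$.
\item Suppose $K|_U$ is a vector bundle in degree $0$. Then an endomorphism $g$ of $K$ in $D(R)$ that vanishes on $U$ has a \emph{unique} lift $\tilde g\in\Hom_{D(R)}(K,K\otimes\Gamma)$. This follows from the local cohomology sequence, since $\Ext^{-1}_U(K|_U,K|_U)=0$.
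\end{enumerate}
If $K$ is supported on $Z$, then $\Hom_Z(K,K)=\End_{\cC}(K)$, so every endomorphism of $K$ has a trace with supports.

\begin{lem}\label{lem:residue}
There is a sign, depending only on $n$, such that $\delta=\pm(x_1\cdots x_n)^{-1}\xi_1\cdots\xi_n$ satisfies $\tr_Z(u_1\cdots u_n\mid K)=\chi(K)\,\delta$ for every perfect complex $K$ supported on $Z$.
\end{lem}

\begin{proof}
We first show that the left side is additive. Represent a distinguished triangle of complexes supported on $Z$ by a based free complex $K$, a subcomplex $K'$ spanned by part of the basis, and $K''=K/K'$. Let $\mathcal T$ be the complex of endomorphisms of $K$ preserving $K'$. It contains the cocycle $\partial_1\mathrm d\cdots\partial_n\mathrm d$. It is acyclic on $U$, being an extension of $\End(K')\oplus\End(K'')$ by $\Hom(K'',K')$. So the class of the cocycle lifts to $\mathcal T\otimes\Gamma$. The diagonal blocks of this lift are the corresponding lifts for $K'$ and $K''$. Taking supertraces gives additivity.

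It remains to treat the Koszul complex $\bigotimes_iK_i$, where $K_i=(R\xrightarrow{x_i}R)$. Here $u_i$ acts only on $K_i$, and the trace with supports is the product of $n$ one-variable traces. For $K_i$, the lift of the identity is given by the contracting homotopy $1/x_i$ over $R[1/x_i]$, while $\partial_i\mathrm d=1$. The one-variable trace is therefore $\pm\xi_i/x_i$.
\end{proof}

\subsection{A trace formula}
Fix a bundle $E$ of rank $r$ on $U$, with $1\leq r\leq n-1$, and a finitely generated extension $M$. For $m>r$, the antisymmetrizer $a_m$ vanishes on $E^{\otimes m}$. By (T3) it has a unique lift $\tilde a_m$. For $\varphi_1,\ldots,\varphi_m\in\End_{\cC}(M)$, put
\[
D(\varphi_1,\ldots,\varphi_m)=\tr_Z\bigl(\tilde a_m\circ(\varphi_1\otimes\cdots\otimes\varphi_m)\bigr).
\]
By uniqueness, $\tilde a_m$ commutes with permutations. Hence $D$ is symmetric in its arguments.

\begin{prop}\label{prop:trace}
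We have $c(M)\,\delta=D(u_1,\ldots,u_n)$.
\end{prop}

\begin{proof}
Let $M'=M\oplus R^{n-1-r}$. The endomorphisms $u_i$ of $M'$ factor through the summand $M$. By (T3), the component on $M^{\otimes n}$ of the lift $\tilde a_n$ for $M'$ is the lift $\tilde a_n$ for $M$. By (T1), the right side is thus unchanged when $M$ is replaced by $M'$. We may therefore assume $r=n-1$.

We claim that on $\Lambda^mM$ one has
\begin{equation}\label{eq:derivation}
u_i=\mu_1(u_i\otimes1)\Delta_1 .
\end{equation}
For a based free module $P$, consider two extensions of $\Lambda^mP$ by itself. One is $J_i(\Lambda^mP)$. The other is obtained from $J_i(P)\otimes\Lambda^{m-1}P$ by pullback along $\Delta_1$ and pushout along $\mu_1$. The basis splits both. In these splittings, a homomorphism $f$ of based free modules acts on the two extensions by triangular matrices, with off-diagonal entries
\[
\partial_i(\Lambda^mf)\qquad\text{and}\qquad\mu_1(\partial_if\otimes\Lambda^{m-1}f)\Delta_1
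\]
respectively. These agree by the Leibniz rule, so the extensions are functorially isomorphic. Applying this degreewise to a simplicial free resolution of $M$ proves \eqref{eq:derivation}.

Now apply $u_1,\ldots,u_n$ to $\Lambda^nM$ one after another. At each step, naturality moves the new $u_i$ past $\mu_j$, onto $M^{\otimes j}\otimes\Lambda^{n-j}M$. By the Leibniz rule it acts either on one of the $j$ copies of $M$ or on the last factor. In the latter case \eqref{eq:derivation} splits off a further copy of $M$. By induction,
\[
u_1\cdots u_n=\sum_{\{B_1,\ldots,B_j\}}\mu_j(u_{B_1}\otimes\cdots\otimes u_{B_j}\otimes1)\Delta_j
\quad\text{on }\Lambda^nM,
\]
where the sum runs over the partitions of $\{1,\ldots,n\}$ into non-empty blocks.

Let $\tilde1$ be the lift of the identity of $\Lambda^nM$, and let $\theta_j\in\Hom_{D(R)}(M^{\otimes j},M^{\otimes j}\otimes\Gamma)$ be the partial trace of $\Delta_j\tilde1\mu_j$ over $\Lambda^{n-j}M$. By (T1), the term indexed by $\{B_1,\ldots,B_j\}$ has trace with supports
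\[
\tr_Z\bigl(\theta_j\circ(u_{B_1}\otimes\cdots\otimes u_{B_j})\bigr).
\]
Lemma \ref{lem:partial} gives $\bar\theta_j=\binom{n-1-j}{n-j}a_j$. This is $0$ for $j<n$ and $a_n$ for $j=n$. By (T3), $\theta_j=0$ for $j<n$ and $\theta_n=\tilde a_n$. Hence only the partition into singletons contributes, and it contributes $D(u_1,\ldots,u_n)$. We conclude by Lemma \ref{lem:residue}.
\end{proof}

\subsection{Newton's identity with supports}

\begin{lem}\label{lem:newton}
If $m\geq r+2$, then
\[
D(\varphi_1,\ldots,\varphi_m)=\tr(\varphi_1)D(\varphi_2,\ldots,\varphi_m)-\sum_{j=2}^mD(\varphi_2,\ldots,\varphi_j\varphi_1,\ldots,\varphi_m).
\]
\end{lem}

\begin{proof}
In $\Z[S_m]$ we have $a_m=\bigl(1-\sum_{j\geq2}(1\,j)\bigr)(1\otimes a_{m-1})$. Since $m-1>r$, the lift $\tilde a_{m-1}$ exists, and (T3) gives
\[
\tilde a_m=\Bigl(1-\sum_{j\geq2}(1\,j)\Bigr)(1\otimes\tilde a_{m-1}).
\]
The summand $1$ contributes the first term of the formula. The partial trace of $(1\,j)\circ(\varphi_1\otimes1)$ over the first factor is $\varphi_1$ acting on the $j$-th factor. By (T1), the transposition $(1\,j)$ therefore contributes $D(\varphi_2,\ldots,\varphi_j\varphi_1,\ldots,\varphi_m)$.
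\end{proof}

\begin{thm}\label{thm:divisibility}
The image of $c(M)$ in $A$ is divisible by $(n-r-1)!$. If $n>2r$ and $r!\neq0$ in $A$, it is divisible by $(n-1)!/r!$. If $A$ is a field of characteristic $p$, with $n>p$ and $n-r>\min(p,r)$, then $p$ divides $c(M)$.
\end{thm}

\begin{proof}
Put $s=n-r-1$. For a non-empty $B\subset\{1,\ldots,n\}$ with $|B|\leq s+1$, set
\[
D_B=D\bigl(u_B,(u_j)_{j\notin B}\bigr).
\]
There are $n-|B|+1>r$ arguments, so this is defined. If $|B|\leq s$, Lemma \ref{lem:newton} applies. Its first term vanishes by \eqref{eq:traceless}, and we obtain $D_B=-\sum_{j\notin B}D_{B\cup\{j\}}$. Apply this $s$ times, starting from $B=\{1\}$. Each set of cardinality $s+1$ containing $1$ is reached in $s!$ ways. By Proposition \ref{prop:trace},
\begin{equation}\label{eq:main}
c(M)\,\delta=(-1)^s\,s!\sum_{1\in B,\ |B|=s+1}D_B .
\end{equation}
Since $\delta$ belongs to an $A$-basis of $H^n_Z(R)\,\xi_1\cdots\xi_n$, the first assertion follows.

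For the second, we show that all the terms in \eqref{eq:main} are equal. Let $I=\{i_1,\ldots,i_r\}$ have $r$ elements, with complement $I^c$. Let $h_I\in\Hom_Z(M,M)$ be the partial trace of $\tilde a_{r+1}\circ(1\otimes u_{i_1}\otimes\cdots\otimes u_{i_r})$ over the last $r$ factors. Then $D_{I^c}=\tr_Z(h_Iu_{I^c})$.

The underlying morphism $\bar h_I$ is a signed sum over $S_{r+1}$. Each cycle not containing the first letter contributes a factor $\tr(u_B)$, which vanishes. Only the $r!$ cycles of length $r+1$ remain, so
\[
\bar h_I=(-1)^r\,r!\,u_I .
\]
Suppose $\{1,\ldots,n\}=I\sqcup I'\sqcup I''$ with $|I|=|I'|=r$. By (T2) and (T1),
\[
(-1)^rr!\,D_{I^c}=\tr_Z(h_I\bar h_{I'}u_{I''})=\tr_Z(\bar h_Ih_{I'}u_{I''})=(-1)^rr!\,D_{I'^c}.
\]
We may cancel $r!$, because $H^n_Z(R)$ is free over the domain $A$. If $n>2r$, two $r$-element sets that differ in one element are both disjoint from some third $r$-element set. It follows that $D_{I^c}$ is independent of $I$. The sum in \eqref{eq:main} has $\binom{n-1}{r}$ terms, and $s!\binom{n-1}{r}=(n-1)!/r!$. This proves the second assertion.

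The last assertion follows from the first if $s\geq p$. Otherwise its hypotheses give $r<p\leq n-1$ and $n>2r$, and it follows from the second.
\end{proof}

\section{Bundles that do not descend}\label{s:construction}
In the first two subsections, $k$ is an algebraically closed field, $p$ is any prime, and $d\geq1$. We adapt the classical approach to sections of Stiefel manifolds through Thom spaces over projective space \cite{James,Atiyah,AW}. The additional difficulty is to obtain unstable maps without a $\PP^1$-suspension theorem at the characteristic. We overcome it by increasing $n$, trading trivial summands for copies of $\O(1)$.

\subsection{Thom spaces over projective space}
Let $W=k^{d+1}$, and let $J$ be the variety of rank $1$ idempotents $\varpi$ of $W$. It is affine of dimension $2d$, and $\varpi\mapsto\operatorname{im}\varpi$ makes it a Jouanolou device for $\PP^d$. Write $H$ for the pullback of $\O(1)$ and $aH$ for $H^{\oplus a}$.

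For a bundle $V$ on $J$, let $S^V$ be its Thom space in the pointed $\A^1$-homotopy category over $J$, and let $\Th(V)$ be its Thom space over $k$. Suppose $V$ and $V'$ have equal rank. A map $S^V\to S^{V'}$ multiplies Thom classes in motivic cohomology by an element of $H^{0,0}(J)=\Z$. We call this integer its degree; it can be computed on the fiber over any $k$-point. We write $V\rightsquigarrow V'$ if there is such a map of degree prime to $p$. This relation is transitive, and it is preserved by adding the same bundle to both sides.

\begin{lem}\label{lem:trade}
There are integers $m\geq1$ and $a\geq0$ such that $\O^m\oplus aH\rightsquigarrow(m+a)H$.
\end{lem}

\begin{proof}
Take the compact objects of the stable motivic homotopy category over $J$, and tensor the morphism groups with $\Z_{(p)}$. Thom spectra define a homomorphism from $K_0(J)$ to the group of isomorphism classes of invertible objects of this category.

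Fix $q\geq2$ prime to $p$. For a line bundle $L$, the $q$-th power map $S^L\to S^{L^{\otimes q}}$ is stably multiplication by $q$ on any open set that trivializes $L$, since $-1$ is a square in $k$ \cite[\S2.1]{AFH}. By Mayer--Vietoris its cone is killed by a power of $q$, so it is an isomorphism in our category. The group $K_0(J)=K_0(\PP^d)$ is generated by line bundles. The kernel of our homomorphism therefore contains the image of $\psi^q-1$. This image has finite index among the classes of rank zero, where $\psi^q$ has eigenvalues $q,\ldots,q^d$.

Thus $m([H]-1)$ lies in the kernel for some $m\geq1$. Clearing denominators, we get a stable map $S^{\O^m}\to S^{mH}$ of degree prime to $p$. A stable map between suspension spectra of compact spaces is represented by an unstable map after finitely many $T$-suspensions \cite[Theorem 5.2]{V98}. So $\O^m\oplus\O^b\rightsquigarrow mH\oplus\O^b$ for some $b$. Since $J$ is affine, $\O^b$ is a direct summand of $aH$ for some $a$. Add a complement to both sides.
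\end{proof}

\begin{lem}\label{lem:topcell}
Let $n$ be a sufficiently large multiple of $m$, and put $r=n-d-1$. There is a pointed map $T^{\wedge(n-1)}\to\Th(rH)$ in the $\A^1$-homotopy category such that the induced homomorphism
\[
\Z=CH^d(J)\cong\tilde H^{2n-2,n-1}(\Th(rH))\longrightarrow\tilde H^{2n-2,n-1}(T^{\wedge(n-1)})=\Z
\]
is multiplication by an integer prime to $p$.
\end{lem}

\begin{proof}
We apply \cite[Theorem 2.11]{V03} to $\PP^d$. It gives a bundle $\nu$, of some rank $v$, whose sum with the tangent bundle is trivial in $K_0$. It also gives an unstable map $T^{\wedge(v+d)}\to\Th(\nu)$ inducing the degree homomorphism on $CH^d(\PP^d)$. Pull $\nu$ back to $J$. It suffices to show that $\nu\oplus\O^{r-v}\rightsquigarrow rH$, for we can then compose with the $(r-v)$-fold suspension of this map.

We have $[\nu]=v+d+1-(d+1)[H]$. By Serre's splitting theorem, $\nu\oplus\O^t\cong aH\oplus C$ for some bundle $C$ once $t$ is large. Choose such a $t$ for which $N=v+d+1+t$ is divisible by $m$. Repeated use of Lemma \ref{lem:trade} gives
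\[
\nu\oplus\O^{r-v}\cong aH\oplus C\oplus\O^{n-N}\rightsquigarrow(a+n-N)H\oplus C .
\]
The last bundle has class $(r-N)[H]+N$. For large $n$ we have $r>2d$ and $r-N\geq a$. By Bass's cancellation theorem the bundle is then isomorphic to $(r-N)H\oplus\O^N$. Further use of Lemma \ref{lem:trade} gives $(r-N)H\oplus\O^N\rightsquigarrow rH$.
\end{proof}

\subsection{From Thom spaces to frames}

\begin{prop}\label{prop:existence}
For $n$ and $r$ as in Lemma \ref{lem:topcell}, there are a rank $r$ bundle $P$ on $Q_{2n-1}$ and an integer $e\geq1$ prime to $p$ such that $P\oplus\O^d\cong\pi^*E_e$.
\end{prop}

\begin{proof}
Let $\mathrm{St}$ be the variety of linear injections $W\to W\oplus k^r=k^n$. Evaluation at a fixed non-zero $w_0\in W$ gives a morphism $\mathrm{ev}\colon\mathrm{St}\to U_n$. We use a version of the reflection map \cite{James,Williams}.

A point of the total space $V$ of $\O\oplus rH$ is a triple $(\varpi,\lambda,\ell)$, where $\varpi\in J$, $\lambda$ is a scalar, and $\ell\colon\operatorname{im}\varpi\to k^r$ is linear. To it we assign the linear map
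\[
w\longmapsto\bigl((1-\varpi)w+\lambda\varpi w,\ \ell(\varpi w)\bigr).
\]
This map is injective exactly when $(\lambda,\ell)\neq0$. On the section $\sigma$ given by $(\lambda,\ell)=(1,0)$ it is the standard inclusion. Writing $V^0$ for the complement of the zero section, we obtain a pointed map $\phi\colon V^0/\sigma\to\mathrm{St}$.

Let $Y\subset V^0$ be the union, as sheaves, of $\{\lambda=1\}$ and $\{\ell\neq0\}$. The inclusions $\sigma\subset\{\lambda=1\}\subset Y$ are $\A^1$-weak equivalences. The cover of $V^0$ by $\{\lambda\neq0\}$ and $\{\ell\neq0\}$ identifies $V^0/Y$ with $\gm\wedge\Th(rH)$. Hence $V^0/\sigma\simeq\gm\wedge\Th(rH)$.

We claim that $\mathrm{ev}\circ\phi$ induces an isomorphism on $\tilde H^{2n-1,n}$. Its simplicial suspension is the map $V/V^0\to\A^n/U_n$ given by evaluation at $w_0$. The inverse image of the origin in $V$ has equations
\[
(1-\varpi)w_0=0,\qquad\lambda\varpi w_0=0,\qquad\ell(\varpi w_0)=0 .
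\]
The first cuts out the reduced fiber of $J\to\PP^d$ over $[w_0]$. There the others become $\lambda=0$ and $\ell=0$. So the inverse image is smooth of codimension $n$, and its class generates $\tilde H^{2n,n}(V/V^0)\cong CH^d(J)$. This proves the claim.

Smash the map of Lemma \ref{lem:topcell} with $\gm$ and compose with $\phi$. We obtain $g\colon U_n\to\mathrm{St}$ in the $\A^1$-homotopy category such that $\mathrm{ev}\circ g$ has degree $e$ prime to $p$. After precomposing with a map of degree $-1$ if necessary, we have $e\geq1$ and $\mathrm{ev}\circ g=f_e$.

Let $\mathcal Q$ be the cokernel of the universal injection on $\mathrm{St}$. It has rank $r$ and fits in an exact sequence
\[
0\longrightarrow(W/kw_0)\otimes\O\longrightarrow\mathrm{ev}^*E_1\longrightarrow\mathcal Q\longrightarrow0 .
\]
The sequence splits on a Jouanolou device of $\mathrm{St}$, so $\mathcal Q\oplus\O^d$ and $\mathrm{ev}^*E_1$ define the same motivic bundle. By \cite[Theorem 1]{AHW}, the motivic bundle $(g\pi)^*\mathcal Q$ on the affine variety $Q_{2n-1}$ comes from an algebraic bundle $P$, and $P\oplus\O^d\cong\pi^*f_e^*E_1=\pi^*E_e$.
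\end{proof}

\begin{thm}\label{thm:nondescent}
If $k$ has characteristic $p$ and $d\geq p$, then the bundle $P$ of Proposition \ref{prop:existence} is stably trivial and is not pulled back from $U_n$.
\end{thm}

\begin{proof}
The sequence defining $E_e$ splits on $Q_{2n-1}$, so $P\oplus\O^{d+1}$ is trivial. Suppose $P\cong\pi^*E$. Then $c(E)=e$ in $\Z/(n-1)!$, by Proposition \ref{prop:invariance} and Example \ref{ex:Ee}. Since $n-r-1=d\geq p$, Theorem \ref{thm:divisibility} shows that $c(E)$ is represented by a multiple of $p$. As $p$ divides $(n-1)!$ but not $e$, this is a contradiction.
\end{proof}

\subsection{Complements}
Let $F$ be a bundle of rank $r\leq n-1$ on $\PP^{n-1}$ over a field. Factor its Chern polynomial as $\prod_{i=1}^r(1+\lambda_ih)$ with $\lambda_i\in\cplx$, and put
\[
\sigma(F)=(n-1)!\sum_{i=1}^r\binom{\lambda_i}{n}.
\]
Integrality of the sum $\sum_i\binom{\lambda_i}{n}$ is the Schwarzenberger condition that first appears on $\PP^n$ \cite[Chapter I, \S6]{OSS}. In positive characteristic, part of it already holds on $\PP^{n-1}$.

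\begin{cor}\label{cor:projective}
Let $E$ be the pullback of $F$ to $U_n$. Then $\sigma(F)$ is an integer and $\sigma(F)\equiv(-1)^nc(E)\bmod(n-1)!$. In characteristic $p$, if $r\geq1$, $n>p$ and $n-r>\min(p,r)$, then $p$ divides $\sigma(F)$.
\end{cor}

\begin{proof}
Extend $E$ to a finitely generated graded module $M$. A graded free resolution of $M$ defines a class $\kappa=\sum_wm_w[\O(w)]\in K_0(\PP^n)$ that restricts to $[F]$ on $\PP^{n-1}$. The graded complex $\Lambda^n(M\oplus R^{n-1-r})$ has homology of finite length. Hence
\[
\gamma^n(\kappa-r)=\lambda^n(\kappa+n-1-r)=c(M)\,[\mathrm{pt}],
\]
that is, $c_n(\kappa)=c(M)$. The lower Chern classes of $\kappa$ are those of $F$. By Newton's formulas, $\sum_wm_ww^j=\sum_i\lambda_i^j$ for $j<n$, while for $j=n$ the left side exceeds the right by $(-1)^{n-1}n\,c(M)$. Therefore
\[
\sum_wm_w\binom wn=\sum_i\binom{\lambda_i}n+(-1)^{n-1}\frac{c(M)}{(n-1)!}.
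\]
The left side is an integer, which proves the congruence. The last statement follows from Theorem \ref{thm:divisibility}.
\end{proof}

\begin{ex}\label{ex:P5}
For a rank $2$ bundle on $\PP^5$ with $c_1=0$, one finds $\sigma=-c_2(c_2^2-85c_2+274)/3$. There is a topological rank $2$ bundle on $\PP^4_{\cplx}$ with $(c_1,c_2)=(0,3)$, since the Schwarzenberger condition $12\mid c_2(c_2+1)$ is sufficient there \cite{AR}. Pull it back along the map that squares the coordinates. This multiplies the obstruction to extending it to $\PP^5_{\cplx}$ by $2^5$, and that obstruction lies in $\pi_9(BSU(2))=\Z/2$. We obtain a topological rank $2$ bundle on $\PP^5_{\cplx}$ with $(c_1,c_2)=(0,12)$. Here $\sigma=2408$ is prime to $15$. So no algebraic rank $2$ bundle on $\PP^5$ has these Chern classes in characteristic $3$ or $5$.
\end{ex}

Finally we return to the bundles of \cite{AF}. Say that a bundle on $\A^n_{\cplx}\setminus0$ has \emph{good reduction at $p$} if it comes from a bundle on $\A^n_A\setminus0$, for some discrete valuation ring $A\subset\cplx$ of residue characteristic $p$.

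\begin{cor}\label{cor:Q11}
Let $E$ be a rank $2$ algebraic bundle on $\A^6_{\cplx}\setminus0$, with topological class $\alpha\in\pi_{11}(BSU(2))\cong\Z/15$. If $E$ has good reduction at $p\in\{3,5\}$, then the $p$-primary component of $\alpha$ vanishes. In particular, $\alpha=0$ if $E$ comes from a bundle on $\A^6\setminus0$ over the ring of integers of a number field.
\end{cor}

\begin{proof}
There are exactly $120$ isomorphism classes of rank $5$ algebraic bundles on $Q_{11}$ over $\cplx$ \cite{AFspheres}. By Proposition \ref{prop:invariance} and Example \ref{ex:Ee}, they are represented by the $\pi^*E_e$ with $1\leq e\leq120$. Hence $\pi^*E\oplus\O^3\cong\pi^*E_e$ with $e\equiv c(E)\bmod120$.

Topologically, $E_1$ is associated with $SU(6)\to S^{11}$, so it generates $\pi_{11}(BSU(5))\cong\Z/120$. The class of $E_e=f_e^*E_1$ is $e$ times this generator. By Theorem \ref{thm:divisibility}, the image of $e$ in $A$ is divisible by $5!/2!=60$, so $p$ divides $e$. The image of $\alpha$ in $\pi_{11}(BSU(5))$ thus has trivial $p$-primary component. The map $\pi_{11}(BSU(2))\to\pi_{11}(BSU(5))$ is injective \cite[Proposition 4.2.1]{AF}, and the result follows.
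\end{proof}

\end{document}
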